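\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eg}{\mathfrak{e}}\newcommand{\hg}{\mathfrak{h}}
\newcommand{\sg}{\mathfrak{s}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

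\title[Complete Einstein metrics]{Complete Einstein metrics on all open manifolds of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The complete Einstein manifolds in the literature have rather special topological types.
We prove that every connected non-compact manifold of dimension $n\geq4$ admits a complete metric with $\Ric=-(n-1)g$.
The metric is built along a handle decomposition, and the main difficulty lies in the handles of index $n-1$ when $n\geq5$.
We overcome it by degenerating and deforming solvable Lie algebras of negative Ricci curvature, which lets us insert a large hyperbolic ball into a product of hyperbolic manifolds of dimensions two and three.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

One of the basic questions about Einstein metrics asks which manifolds carry a complete one (see the introduction of \cite{Be}).
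In dimension three such a metric has constant curvature, so that even $S^2\times\RR$ has none.
Closed four-manifolds are subject to obstructions such as the Hitchin--Thorpe inequality.

This paper deals with \emph{open} manifolds, that is, connected non-compact manifolds without boundary.
The known examples with negative Einstein constant come mainly from three sources.

The first one is symmetry.
It gives the Einstein solvmanifolds \cite{He} and the metrics of cohomogeneity one \cite{Bo}.
By a theorem of B\"ohm and Lafuente \cite{BL}, all the homogeneous examples are diffeomorphic to $\RR^n$.
The second source is complex geometry, beginning with the work of Cheng and Yau \cite{CY} on pseudoconvex domains.

The third source is the theory of conformally compact metrics \cite{GL,Bi,Le,An}.
Here new topological types have been obtained by boundary connected sum, by Mazzeo and Pacard \cite{MP}, and by Dehn filling \cite{Cr}; see also \cite{LL} for recent examples with cusps.
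Gluing along submanifolds of positive dimension is left as a question in \cite{MP}.
For any closed manifold $M$, Gursky and Sz\'ekelyhidi \cite{GS} found Einstein metrics on $M\times(0,1]$ which are complete at the open end.

Our goal is to show that from dimension four on there is no restriction at all.

\begin{theorem}\label{thm:main}
Every open manifold of dimension $n\geq4$ admits a complete Riemannian metric $g$ with $\Ric_g=-(n-1)g$.
\end{theorem}

Neither orientability nor finite topological type is assumed.
For instance, the theorem applies to $M\times\RR$ for every connected $M$ of dimension at least three, and to every closed connected manifold of dimension at least four with one point removed.

We construct the metric one handle at a time.
Along a handle of index at most $n-2$, the core can be made almost flat, and so it may have any shape.
Along a handle of index $n-1$ this is forbidden by the Gauss equation.
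We replace the core of such a handle by the complement of a large hyperbolic ball in a closed manifold $\Sigma^{n-1}$.
In order to remove the extra topology afterwards, we need $\Sigma$ to embed in $\RR^n$.
We do not know whether closed hyperbolic manifolds with this property exist in all dimensions.
Products of hyperbolic surfaces do embed, but they have the wrong local geometry.

At this point we use the idea of E.~Lauret and Will \cite{LW1}, which goes back to earlier work of Will and is surveyed as the \emph{degeneration principle} in \cite{LW2}.
They start from a Lie algebra with the desired topology, degenerate it to a solvable one, and transfer an open curvature condition back from the limit.
Directions which are not expanded get their negative Ricci curvature by acting through operators that are not skew-symmetric.
In the same way, we pass from a product of hyperbolic spaces to $\HH^{n-1}$ by a chain of degenerations and deformations of Ricci negative Lie algebras, each of which is a totally geodesic hypersurface of a complete Einstein manifold.
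Running slowly through the chain produces the hyperbolic ball inside the product (Proposition~\ref{prop:Sigma}).

The Einstein equation is not an open condition.
Its substitute for openness is the gluing theorem, Theorem~\ref{thm:gluing}, where negative Ricci curvature is what allows us to solve the constraint equations.
As in \cite{An,MP}, we let the conformal infinity vary.
A Runge type lemma gives a uniform version of this device, so that we never have to show that the local models are non-degenerate.

Section~\ref{sec:prelim} fixes the analytic setting, and Section~\ref{sec:gluing} proves the gluing theorem.
The local models and the chain of Lie algebras are given in Section~\ref{sec:models}.
The last section contains the topological argument and the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\textit{In the whole paper $n\geq4$ and $m=n-1$, and an $n$-dimensional metric is called Einstein when $\Ric_g=-mg$.}

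\subsection{The Einstein operator}
We write $E(g)=\Ric_g+mg$, and $E'$ for the linearization of $E$ at $g$.
For a symmetric $2$-tensor $h$ we put $\widehat h=h-\frac12(\tr h)g$ and $\cB h=-\dv\widehat h$.
Let $\delta^*$ be the symmetrized covariant derivative on $1$-forms, and let $L=\Delta_L+2m$, where $\Delta_L$ is the Lichnerowicz Laplacian.
Then (see \cite{Be,Bi})
\begin{equation}\label{eq:basic}
\cB E(g)=0,\qquad 2\cB\delta^*=\square:=\nabla^*\nabla-\Ric,\qquad E'=\tfrac12L-\delta^*\cB .
\end{equation}
Moreover, $2E'\delta^*\xi$ is the Lie derivative of $E(g)$ along $\xi$, and $\cB E'h$ is bilinear in the $1$-jets of $h$ and $E(g)$.
Thus both are small when $E(g)$ is.

Suppose that $g=dr^2+h_r$.
Put $A=\frac12h_r^{-1}\partial_rh_r$ and $H=\tr A$, and let $T$ denote the part tangent to the level sets of $r$.
Then
\begin{equation}\label{eq:Gauss}
\begin{gathered}
\Ric^T=\Ric_{h_r}-\partial_rA-HA,\qquad \Ric(\partial_r,\partial_r)=-\partial_rH-|A|^2,\\
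\widehat E(\partial_r,\cdot)^T=\dv A-dH,\qquad
-2\widehat E(\partial_r,\partial_r)=\scal_{h_r}+|A|^2-H^2+m(m-1).
\end{gathered}
\end{equation}
For a symmetric tensor $\sigma$ with $\sigma_0=\sigma(\partial_r,\partial_r)$ and $\sigma_1=\sigma(\partial_r,\cdot)^T$,
\begin{equation}\label{eq:div}
\begin{aligned}
(\dv\sigma)^T&=(\partial_r+H)\sigma_1+\dv_{h_r}\sigma^T,\\
(\dv\sigma)(\partial_r)&=(\partial_r+H)\sigma_0+\dv_{h_r}\sigma_1-\langle A,\sigma^T\rangle .
\end{aligned}
\end{equation}

\subsection{Tame metrics}
Let $X$ be a compact $n$-manifold with interior $X^\circ$ and no closed component.
We fix a smooth structure on its double for which the reflection is smooth, and call a tensor on the double \emph{even} if it is invariant under the reflection.
Let $w$ be a smooth odd function, positive on $X^\circ$, with $dw\neq0$ on $\partial X$.
A metric on $X^\circ$ is \emph{tame} if
\begin{equation}\label{eq:tame}
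g=w^{-2}\bar g+k,
\end{equation}
where $\bar g$ is a smooth even metric with $|dw|_{\bar g}=1$ on $\partial X$, and $|\nabla^jk|=O(w^{3/2})$ for all $j$ with respect to $w^{-2}\bar g$.
Such a metric is complete, and its curvature tends to $-1$ as $w\to0$.
We set
\[
\|h\|_j=\|w^{-3/2}h\|_{C^{j,1/2}(X^\circ,g)},
\]
and denote the corresponding Banach space by $C^j_*$.

The conformal change formula reads
\[
E(w^{-2}\bar g)=\Ric_{\bar g}+w^{-1}\big((n-2)\nabla^2w+(\Delta w)\bar g\big)+mw^{-2}(1-|dw|^2)\bar g .
\]
By parity, $\nabla^2w$ vanishes on $\partial X$ and $1-|dw|^2$ vanishes there to second order.
Hence this tensor is $C^j$ up to the boundary if $\bar g$ is $C^{j+2}$, and its $g$-norm is $O(w^2)$.

Let $\cA$ be the space of even symmetric tensors of class $C^4$ whose normal-normal component vanishes on $\partial X$.
By the last paragraph,
\[
\Phi(\bar k,h)=E(g')+\delta^*_{g'}\cB_gh,\qquad g'=g+w^{-2}\bar k+h,
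\]
is a smooth map from a neighborhood of $0$ in $\cA\times C^2_*$ to $C^0_*$.
Its differential at $0$ is
\[
\cL(\bar k,h)=E'(w^{-2}\bar k+h)+\delta^*\cB h=E'(w^{-2}\bar k)+\tfrac12Lh .
\]
We say that $g$ is \emph{good} if it is tame and Einstein and $\cL$ is surjective.
This does not depend on the choice of $w$ and $\bar g$.

The next lemma is the barrier argument of \cite{GL}.
Its constants depend only on local bounds for the data in \eqref{eq:tame}.

\begin{lemma}\label{lem:barrier}
Let $g$ be tame.
\begin{enumerate}
\item There are a cutoff function $\chi(w)$ vanishing near $w=0$ and $\Lambda>0$ such that $L+\Lambda\chi:C^2_*\to C^0_*$ is invertible.
\item If $\Ric\leq-1$, then $\square:C^{j+2}_*\to C^j_*$ is invertible for all $j$. The same holds with the weight $w^2$ in place of $w^{3/2}$.
\item The hyperbolic metric on the ball is good.
\end{enumerate}
\end{lemma}

\begin{proof}
As $w\to0$, one has $-\Delta w^\nu/w^\nu\to\nu(m-\nu)$, which is at least $9/4$ for $\nu=3/2$, while $L-\nabla^*\nabla\geq-2-o(1)$.
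So for suitable $\chi$ and $\Lambda$ we get $|h|\leq8|(L+\Lambda\chi)h|$ at any interior maximum of $|h|/w^{3/2}$.
Solving Dirichlet problems on an exhaustion and applying the Schauder estimates gives (1).
For (2), use first a constant as a barrier, and then $w^\nu$ near the boundary.
On $\HH^n$, the function $f=\sech^{3/2}(\operatorname{dist}(o,\cdot))$ satisfies $-\Delta f\geq\frac94f$ everywhere.
Thus one can take $\Lambda=0$, which proves (3).
\end{proof}

\subsection{Models}\label{subsec:models}
Let $n=p+q$ with $p,q\geq1$.
We write $r$ for the norm on $\RR^q$, and compactify $\RR^q$ to the hemisphere $S^q_+$ by $r\theta\mapsto(\sech r,\theta\tanh r)$.
Here we always take $w=\sech r$.

For a completely solvable Lie bracket $\mu$ on Euclidean $\RR^p$, let $G_\mu$ be the simply connected group with its left-invariant metric.
In exponential coordinates, this metric depends continuously on $\mu$.
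A \emph{family of models} is a compact set $\cK$ of such brackets, together with Einstein metrics $g_\mu=dr^2+h_r$ on $G_\mu\times\RR^q$, which are invariant under $G_\mu\times\mathrm O(q)$, extend the metric of $G_\mu\times\{0\}$, and satisfy the following properties:
\begin{enumerate}
\item[(M1)] $g_\mu$ depends continuously on $\mu$ in $C^\infty_{\mathrm{loc}}$.
\item[(M2)] For each $r_*>0$, $h_r$ extends holomorphically to a half strip $\operatorname{Re}r>r_*$, $|\operatorname{Im}r|<c$. There $e^{-2r}h_r=h_\infty+O(e^{-7r/4})$ uniformly in $\mu$, where $h_\infty$ is a metric.
\item[(M3)] Every local isometry $\psi$ from $G_\mu$ to $G_\nu$ satisfies $(\psi\times\Id)^*g_\nu=g_\mu$.
\item[(M4)] If $G_\mu$ is $\HH^p$, then $g_\mu=dr^2+\cosh^2r\,g_{\HH^p}+\sinh^2r\,g_{S^{q-1}}$.
\end{enumerate}
By (M1) and (M2), $g_\mu$ has the form \eqref{eq:tame} with $\bar g=w^2(dr^2+e^{2r}h_\infty)$ near the boundary.
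Furthermore, $\bar g$ and $k$ depend continuously on $\mu$, locally over $G_\mu$, in every $C^j$ and in every $C^j_*$ respectively.

A sequence of Riemannian $p$-manifolds $M_i$, possibly with boundary, is \emph{modelled on $\cK$} if the following holds along every subsequence.
Whenever $z_i\in M_i$ and $\operatorname{dist}(z_i,\partial M_i)\to\infty$, a further subsequence of $(M_i,z_i)$ converges smoothly to a complete manifold locally isometric to some $G_\mu$, $\mu\in\cK$.
The condition on the distance is void if there is no boundary.

\section{Existence of Einstein metrics by gluing}\label{sec:gluing}

Let $g_0$ be a good metric on $X_0$.
In the normal collar of $\bar g_0$ we can write
\[
g_0=x^{-2}(dx^2+\gamma)+k_0,
\]
where $\gamma$ is a metric on $\partial X_0$ and $k_0$ lies in every $C^j_*$.
We extend $x$ to a positive function on $X_0^\circ$.
Let $F\subset\partial X_0$ be a closed submanifold of dimension $p-1$ with trivialized normal bundle, and let $\gamma_F$ be its induced metric.
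The normal bundle has rank $q=n-p\geq1$.

\begin{theorem}\label{thm:gluing}
Let $\cK$ be a family of models.
If $q=1$, assume that every $G_\mu$, $\mu\in\cK$, has negative Ricci curvature.
Let $(M_i,\beta_i)$ be compact $p$-manifolds with boundary $F$, modelled on $\cK$, and having collars isometric to $([0,2i]\times F,\ dt^2+e^{2t}\gamma_F)$.
Then, for $i$ large,
\[
X_i=X_0\cup_{F\times D^q}(M_i\times D^q)
\]
admits a good metric, and these metrics converge to $g_0$ in $C^{2,1/2}$ on compact subsets of $X_0^\circ$.
\end{theorem}

\subsection{Approximate solutions}
We make the framing orthonormal and use the normal exponential map of $F$, with fiber coordinate $z\in\RR^q$.
Put $x=e^{-t}\sech r$ and $|z|=e^{-t}\tanh r$.
For $t_0$ large, this identifies a deleted neighborhood of $F$ in $X_0$ with $(t_0,\infty)\times F\times S^q_+$, and
\[
g_*:=x^{-2}(dx^2+|dz|^2+\gamma_F)=dr^2+\cosh^2r\,(dt^2+e^{2t}\gamma_F)+\sinh^2r\,g_{S^{q-1}} .
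\]
We extend $t$ to $X_0\smallsetminus F$ as a smooth even function, at most $t_0$ outside this neighborhood, and to $M_i$ as the distance to the boundary.
Then $X_i$ is the union of $\{t<2i\}\subset X_0\smallsetminus F$ and the \emph{tube} $(M_i\cap\{t>t_0\})\times S^q_+$.
The identification respects the doubles, and the functions $e^tx$ and $\sech r$ fit together to a function $w$.

Cover $M_i\cap\{t\geq i+2\}$, with bounded multiplicity, by balls of a fixed small radius.
Each ball has a map into some $G_\mu$ which is closer and closer to an isometry, in every $C^j$, as $i\to\infty$.
We pull back $g_\mu$ by these maps, use $g_*$ over $\{t<i+3\}$, and patch by a partition of unity on $M_i$ with uniformly bounded derivatives.
The result is an $\mathrm O(q)$-invariant metric $\tilde g_i=dr^2+h_r$ on the tube.
Let $g_i$ be equal to $g_0$ for $t\leq i$ and to $\tilde g_i$ for $t\geq i+1$, interpolated by a fixed cutoff function of $t-i$.
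It is tame, and we patch the data $(\bar g,k)$ in the same way.

\begin{lemma}\label{lem:conv}
Let $z_i\in M_i$ with $t(z_i)\to\infty$.
Over a ball of fixed radius around $z_i$, the data $(\bar g,k)$ of both $g_i$ and $\tilde g_i$ subconverge to those of one model $g_\mu$, in every $C^j$ and every $C^j_*$ respectively.
Consequently, the data of $g_i$ satisfy uniform local bounds, and $\|E(g_i)\|_j\to0$ for all $j$.
\end{lemma}

\begin{proof}
The transition maps between the charts subconverge to local isometries, so the claim for $\tilde g_i$ follows from (M1)--(M4).
If $t(z_i)\leq2i$, dilate $x$, $z$ and normal coordinates on $F$ by the factor $e^{t(z_i)}$.
Then both $\gamma$ and $|dz|^2+\gamma_F$ converge to the Euclidean metric, and $k_0$ has size $O(e^{-3t(z_i)/2})$ in $C^j_*$.
Thus $g_i$ and $\tilde g_i$ have the same limit.
Finally, $E(g)\in C^j_*$ depends continuously on the data, and it vanishes for $g_0$ and for the models.
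\end{proof}

\subsection{A Runge type lemma}
We fix a model $g_\mu$ and analytic coordinates $y$ on an open subset of $G_\mu\times S^{q-1}$, defined for $|y|<3$.
For a tangential symmetric tensor $k$, let
\[
\cP k=(\widehat{E'k})^T .
\]
The Cauchy problem for $\cP$ is ill posed.
However, it can be solved approximately, and without spreading the support in $y$.
The change of variable below is of the kind used for Holmgren's theorem in \cite{BG}.

\begin{lemma}\label{lem:Runge}
Let $r_*,\eta>0$, and let $f$ be a smooth tangential tensor with compact support in $\{r_*<r<\infty,\ |y|<1\}$.
There is a tangential tensor $k=w^{-2}\bar k+h$, with $\bar k\in\cA$ smooth and $h$ smooth and compactly supported, both supported in $\{r>r_*,\ |y|<2\}$, such that $\|\cP k-f\|_4<\eta$.
\end{lemma}

\begin{proof}
We first check that the principal symbol of $\cP$ is invertible at every covector $\theta$ with $\theta(\partial_r)=1$.
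Suppose that it kills $k$, and let $\sigma$ be the symbol of $E'$ applied to $k$.
Then $\widehat\sigma^T=0$, and $\widehat\sigma(\theta,\cdot)=0$ by the Bianchi identity, so $\sigma=0$.
By \eqref{eq:basic}, $k$ is the symmetric product of $\theta$ with a covector.
Since $k$ is tangential, $k=0$.

Write $k=e^{2r}\kappa$, where $\kappa$ is a matrix in the coordinates $y$, and normalize the sources likewise.
Linearizing \eqref{eq:Gauss} and using (M2), we get
\[
\cP\kappa=-\tfrac12J(\partial_r^2+m\partial_r)\kappa+e^{-7r/4}\cP_1\kappa+e^{-2r}\cP_2\kappa,\qquad J\kappa=\kappa-(\tr_{h_\infty}\kappa)h_\infty .
\]
Here $\cP_1$ and $\cP_2$ are operators of order at most two, in $\partial_r$ and in $\partial_y$ respectively, with bounded holomorphic coefficients.

On $|y|<1$ put $v=1-|y|^{2l}$ and $s=r+\log v$.
We take $l$ so large that, for some $s_0>r_*$, one has $s>s_0$ on the support of $f$.
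In the coordinates $(s,y)$, the fields $\partial_r$ and $e^{-r}\partial_y$ become $\partial_s$ and $e^{-s}(v\partial_y+(\partial_yv)\partial_s)$.
Let
\[
\Omega_c=\{y+\sqrt{-1}\,y':\ |y|<1,\ |y'|<c\,v(y)\}.
\]
For $c$ small and real $s\geq s_0$, all the coefficients are bounded and holomorphic on $\Omega_c$.
As $|ds|$ is bounded, the first paragraph shows that the coefficient of $\partial_s^2$ has bounded inverse.
Therefore, for $\kappa=v^{20}u$, the equation $\cP\kappa=v^{20}\varphi$ takes the form
\begin{equation}\label{eq:CK}
\partial_s^2u+m\partial_su=e^{-7s/4}\mathcal Qu+\mathcal Q_0\varphi .
\end{equation}
Here $\mathcal Q$ is a combination of the operators $\partial_s^a(v\partial_y)^b$ with $a\leq1$ and $a+|b|\leq2$.
Its coefficients and the matrix $\mathcal Q_0$ are bounded and holomorphic on $\Omega_c$.

We use Ovsyannikov's form of the Cauchy--Kovalevskaya theorem (see \cite[\S17]{Tr}).
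Consider a linear system $\partial_sU=\mathcal M(s)U+\Psi(s)$ in the spaces of bounded holomorphic functions on $\Omega_{c'}$, $c'\leq c$.
Assume that $\mathcal M(s)$ has norm at most $a(s)/(c'-c'')$ from $\Omega_{c'}$ to $\Omega_{c''}$, and that $\Psi$ is integrable with values in the space for $\Omega_c$.
Then the Picard series with zero initial value converges to a bounded solution on $\Omega_{c/2}$, on every interval over which $\int a\,ds$ is small enough in terms of $c$.

Equation \eqref{eq:CK} is such a system for $U=(u,\,v\partial_yu,\,e^{7s/8}\partial_su)$ with $a(s)=Ce^{-7s/8}$, except for a damping term $-(m-\frac78)$ in the last component.
That term generates contractions, so by Duhamel's formula it does not affect the estimate.
Hence there is $\varepsilon>0$ such that \eqref{eq:CK} is solvable with zero Cauchy data on every interval of length $3\varepsilon$ in $[s_0,\infty)$, and also on $[s_1,\infty)$ for $s_1$ large.

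In the latter case, if $\varphi$ has compact support in $s$, then \eqref{eq:CK} gives $u=u_\infty(y)+O(e^{-7s/4})$, with all derivatives $\partial_s$ and $v\partial_y$.
Because of the factor $v^{20}$, the extension of $k$ by zero is of the form $w^{-2}\bar k+h$ with $\bar k\in\cA\cap C^{12}$ and $|\nabla^jh|=O(w^{7/4})$ for $j\leq12$.
Let $\cR$ be the closure in $C^4_*$ of the image under $\cP$ of the tangential tensors with this regularity supported in $\{r\geq s_0,\ |y|\leq1\}$.

Let $\cF(I)$ be the space of sources $v^{20}\varphi$, where $\varphi$ is bounded with all derivatives $\partial_s$ and $v\partial_y$, and vanishes for $s$ outside a compact subset of the interval $I$.
Those for which $\varphi$ is a polynomial in $y$ are dense in $\cF(I)$ for $\|\cdot\|_4$.
Indeed, $w$ is comparable to $v$ on the support, so one may cut off near $v=0$ and then apply the Weierstrass theorem.
It follows that $\cF((s_1,\infty))\subset\cR$.

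Suppose now that $\cF((s'+\varepsilon,\infty))\subset\cR$, with $s'\geq s_0$.
For a polynomial source in $\cF((s',s'+2\varepsilon))$, we solve on $[s',s'+3\varepsilon]$ and cut the solution off inside $(s'+2\varepsilon,s'+3\varepsilon)$.
The error lies in $\cF((s'+\varepsilon,\infty))$.
By density and a partition of unity in $s$, we get $\cF((s',\infty))\subset\cR$.
After finitely many steps, $f\in\cR$.
Since $\frac74>\frac32$, we may finally cut off $h$ at large $r$, and smooth $h$ and $\bar k$.
\end{proof}

\subsection{The linear estimate}
We write $\cL_i$ and $\Phi_i$ for the maps associated with $g_i$.

\begin{proposition}\label{prop:linear}
There is $C$ such that, for $i$ large, every $f\in C^0_*$ is equal to $\cL_iu$ for some $u$ with $\|u\|\leq C\|f\|_0$.
\end{proposition}

\begin{proof}
By iteration, it is enough to achieve $\|\cL_iu-f\|_0\leq\frac12\|f\|_0$.
Arguing by contradiction, it is then enough to prove the following.
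Given $f_i$ with $\|f_i\|_0=1$ along a subsequence, there is a bounded sequence $u_i$ with $\|\cL_iu_i-f_i\|_0\leq\frac12$ for $i$ large.

We omit the index $i$.
In Steps 2--4, \emph{bounded} refers to the norms of all orders.
A sequence of tensors is \emph{negligible} if all its norms $\|\cdot\|_j$, taken over unit balls around points $z_i\in M_i$, tend to zero whenever $t(z_i)\to\infty$.
By Lemma~\ref{lem:conv}, we may compute with $\tilde g_i$ on the tube at the cost of negligible terms.

\smallskip
\emph{Step 1: smoothing.}
Let $h=2(L+\Lambda\chi)^{-1}f$, as in Lemma~\ref{lem:barrier}.
Then $f-\cL(0,h)=\frac12\Lambda\chi h$ is bounded in $C^2_*$, and $w$ is bounded below on its support.
We mollify it at a small fixed scale.
At the cost of an error $\frac1{10}$, we may thus assume that $f$ is bounded in every $C^j_*$ and supported in $\{w\geq c\}$, with $c>0$ fixed.

\smallskip
\emph{Step 2: the gauge.}
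Put $\zeta=2\square^{-1}\cB f$ and $\rho=f-\delta^*\zeta$.
Then $\cB\rho=0$, and $\rho=O(w^2)$ with all derivatives.
For any bounded $k=w^{-2}\bar k+h$, the form $\xi=2\square^{-1}(\zeta-\cB h)$ satisfies
\[
f-\cL(\bar k,h+\delta^*\xi)=\rho-E'k-E'\delta^*\xi,\qquad \|E'\delta^*\xi\|_0\to0 .
\]
So our task is to make $\rho-E'k$ small.
Note that $\cB(\rho-E'k)$ is negligible for all such $k$.

\smallskip
\emph{Step 3: the core.}
Fix an integer $N_1$.
We claim that, after subtracting $E'k$ with $k$ bounded and supported in $\{r\leq1\}$, the tensor $\rho$ vanishes to order $N_1$ along $M_i\times\{0\}$, up to a negligible term.

Suppose first that $q=1$, and let $r$ be the signed coordinate on $\RR$ for the moment.
The core is totally geodesic for $\tilde g_i$, and its scalar curvature is $-m(m-1)$ up to a negligible term.
Given a function $\phi$ and a $1$-form $\omega$ on $M_i$, define $S$ by
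\[
S-(\tr S)\beta=\delta^*\omega-\tfrac12(\tr\delta^*\omega)\beta,
\]
and take $k=\phi\beta+2rS$ near $r=0$.
By \eqref{eq:Gauss} and \eqref{eq:basic}, the normal and tangential parts of $\widehat{E'k}(\partial_r,\cdot)$ at $r=0$ are, up to negligible terms,
\[
-\tfrac{m-1}2(-\Delta+m)\phi\qquad\text{and}\qquad-\tfrac12\square_\beta\,\omega .
\]
For $t_0$ and $i$ large, $\Ric_\beta$ is uniformly negative on $\{t\geq t_0\}$.
Hence the Dirichlet problems for both operators have bounded solutions there, by the maximum principle.
Cutting them off near $t=t_0$, we arrange that $\widehat\rho(\partial_r,\cdot)$ is negligible on the core.

Now let $q$ be arbitrary.
Let $E'_0$ and $\cB_0$ be the operators of flat $\RR^p\times\RR^q$, acting on tensors that depend only on $\RR^q$.
Suppose that $\rho$ vanishes to order $j$, and let $\rho_j$ be its Taylor term of degree $j$ in $\RR^q$.
Then $\cB_0\rho_j$ is negligible.
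After a negligible change we may assume that $\cB_0\rho_j=0$, and also that $\widehat\rho_0(\partial_r,\cdot)=0$ if $q=1$ and $j=0$.
We show that $\rho_j=E'_0k$ for a homogeneous polynomial $k$ of degree $j+2$.

Choose $k$ with $-\frac12\Delta k=\rho_j$, so that $\cB_0k$ is harmonic of degree $j+1$.
By \eqref{eq:basic}, we only need $\cB_0k=0$.
If $q=1$, this is automatic for $j\geq1$, and it follows from $\widehat\rho_0(\partial_r,\cdot)=0$ for $j=0$.
If $q\geq2$, every partial derivative is surjective on harmonic polynomials.
So we can cancel $\cB_0k$ by adding harmonic polynomials to the entries $\widehat k_{aa}$ and $\widehat k_{1\alpha}$, where the indices $1$ and $a$ refer to $\RR^q$ and $\alpha$ refers to $\RR^p$.

The solution of least norm depends linearly and $\mathrm O(p)$-equivariantly on $\rho_j$.
It therefore defines a bounded tensor along the core, and subtracting $E'k$ raises the order of vanishing.
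This proves the claim.

\smallskip
\emph{Step 4: the tube.}
Let $\rho'$ be obtained by cutting $\rho$ off in $[r_0,2r_0]$ and in $[r_1,r_1+1]$, so that it is supported in $\{r_0\leq r\leq r_1+1\}$.
Up to a negligible term,
\[
\|\rho-\rho'\|_5\leq\epsilon:=C(r_0^{N_1-6}+e^{-r_1/2}).
\]
We split $(\widehat{\rho'})^T$ by a uniform partition of unity on $M_i\times S^{q-1}$.
We transfer each piece to a nearby model and apply Lemma~\ref{lem:Runge} with $r_*=r_0/2$.
The pairs formed by a model and a piece lie in a precompact set.
Hence, for a given accuracy, finitely many solutions serve for all of them.
The supports have bounded overlap, independently of the accuracy.
Thus for any $\eta>0$ we obtain a bounded $k$ such that $\sigma=\widehat{\rho'}-\widehat{E'k}$ vanishes for $r\leq r_0/2$ and, up to negligible terms,
\[
\|\sigma^T\|_4\leq\eta,\qquad\|\dv\sigma\|_4\leq C\epsilon .
\]

We now integrate \eqref{eq:div} from $r=r_0/2$, first for $\sigma_1$ and then for $\sigma_0$.
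The integrating factor is the volume density of $h_r$, which behaves like $r^{q-1}$ near $0$ and like $e^{mr}$ at infinity.
As $m>\frac32$, we get, locally over $M_i$,
\[
\|\sigma\|_0\leq Cr_0^{-N_0}\big(\|\sigma^T\|_4+\|\dv\sigma\|_4\big),
\]
where $N_0$ depends only on $n$.
We take $N_1=N_0+7$ in Step 3, then $r_0$ small, and finally $r_1$ large and $\eta$ small.
This makes $\rho-E'k$ as small as we wish, up to a negligible term.

Summing up, there are a bounded sequence $u_i$ and a number $t_1$ such that $f_i-\cL_iu_i$ has norm at most $\frac14$ on $\{t\geq t_1\}$ for $i$ large.

\smallskip
\emph{Step 5: the rest.}
Using a slowly varying cutoff function of $t$, we write the remainder as $f'+f''$, where $\|f''\|_0\leq\frac13$ and $f'$ is supported in $\{t\leq t_2\}$ with $t_2$ fixed.
On this set $g_i=g_0$ and $w$ is comparable to $x$.
Since $g_0$ is good, $f'=\cL_{g_0}u'$ with $u'$ bounded in the space $\cA\times C^2_*$ of $X_0$.
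As $x\leq Cw$, the same perturbation is bounded on $\{t\leq i\}$ in the norms of $X_i$.
We multiply it by a fixed function of $t/i$ which equals $1$ for $t\leq i/2$ and $0$ for $t\geq i$.
This produces an error $O(1/i)$, and completes the proof.
\end{proof}

We can now prove the gluing theorem.

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
The maps $\Phi_i$ are uniformly bounded in $C^2$ on a ball of fixed radius, and $\Phi_i(0)=E(g_i)\to0$.
By Proposition~\ref{prop:linear}, the iteration $\cL_i(u^{(j+1)}-u^{(j)})=-\Phi_i(u^{(j)})$, $u^{(0)}=0$, converges to a zero $u_i=(\bar k,h)$ of $\Phi_i$ with $\|u_i\|\to0$.

We may take $\bar k$ smooth.
Indeed, $d\Phi_i(u_i)$ is surjective, and its restriction to $C^2_*$ is Fredholm by Lemma~\ref{lem:barrier}(1).
Hence it is surjective on $\mathcal V\times C^2_*$ for a finite-dimensional space $\mathcal V\subset\cA$ of smooth tensors.
We replace $\bar k$ by a nearby smooth tensor and correct in $\mathcal V\times C^2_*$, by the implicit function theorem.
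By elliptic regularity, $h$ then lies in every $C^j_*$, so that $g'=g_i+w^{-2}\bar k+h$ is tame.

Applying $\cB_{g'}$ to $\Phi_i=0$ gives $\square_{g'}\cB_{g_i}h=0$.
Since $\Ric_{g'}\leq-1$, we get $\cB_{g_i}h=0$, so $g'$ is Einstein.
Its operator $\cL$ differs from $\cL_i$ by $o(1)$ in norm, and is therefore surjective.
Finally, $g_i=g_0$ on $\{t\leq i\}$, which gives the convergence.
\end{proof}

\section{Explicit models}\label{sec:models}

In both families below, the Einstein equation is an autonomous polynomial system.
The unknowns are the eigenvalues $u_j$ of $A$ and some quantities which enter $\Ric_{h_r}$ quadratically, namely inverse radii and structure constants.
By \eqref{eq:Gauss},
\begin{equation}\label{eq:ODE}
u_j'+Hu_j=m+\Ric_j,
\end{equation}
where $\Ric_j$ are the eigenvalues of $\Ric_{h_r}$.
There is an equilibrium at which every $u_j$ is $1$ and the other unknowns vanish.
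The eigenvalues of its linearization are $-m$, $-2m$ and $-1$, so it is a sink.
If a compact family of solutions converges to it, then $\Ric_j$ and $u_j-1$ are $O(e^{-7r/4})$ uniformly.
The same holds on a half strip, because the flow is holomorphic for small complex times.
Thus (M2) follows once we know convergence to the equilibrium.

\subsection{Codimension at least two}
The following metrics are of the type studied by B\"ohm \cite{Bo}.
For $q=2$ they are the anti-de Sitter black holes with flat or hyperbolic horizon (see \cite{An}).

\begin{lemma}\label{lem:Bohm}
Let $q\geq2$.
The simply connected $p$-dimensional spaces of constant curvature $\kappa\in[-1,0]$ are the groups $G_\mu$ of a family of models.
\end{lemma}

\begin{proof}
We take the brackets $[e_1,e_j]=\sqrt{-\kappa}\,e_j$ for $j>1$, and look for a metric $dr^2+a^2g_\kappa+b^2g_{S^{q-1}}$ with $a(0)=1$.
Put $u_1=a'/a$, $u_2=b'/b$ and $V=a^pb^{q-1}$.
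Then \eqref{eq:ODE} reads
\[
(Vu_1)'=V\big(m+(p-1)\kappa a^{-2}\big),\qquad (Vu_2)'=V\big(m+(q-2)b^{-2}\big).
\]
The substitution
\[
u_1=ry_1,\quad u_2=r^{-1}+ry_2,\quad b^{-2}=r^{-2}+y_3,\quad\kappa a^{-2}=\kappa+r^2y_4
\]
gives a system $ry'=\mathcal Ny+c+r^2\Pi(r^2,y)$ with $\Pi$ polynomial.
The matrix $\mathcal N$ has eigenvalues $-q$, $-2$, $-3$ and $2-2q$.
As these are negative, the Briot--Bouquet theorem gives a unique convergent power series solution in $r^2$, continuous in $\kappa$.
The metric is smooth at $r=0$.
By \eqref{eq:div} and the Bianchi identity, $V^2E(\partial_r,\partial_r)$ is constant, hence zero, so the metric is Einstein.

As long as $a\geq1$, we have $(Vu_1)'\geq qV$ and $(V(u_2-u_1))'\geq0$.
Therefore $u_2\geq u_1>0$ throughout.
By \eqref{eq:ODE}, both are bounded away from $r=0$, so the solution is global.
From $u_1'\geq q-Hu_1$ we get $\liminf u_1>0$, and hence $a,b\to\infty$.
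Next, $(u_2-u_1)'=-H(u_2-u_1)+o(1)$ gives $u_2-u_1\to0$.
Then $u_1'=m(1-u_1^2)+o(1)$ gives $u_1\to1$.
This proves (M1) and (M2), and (M3) and (M4) follow from uniqueness.
\end{proof}

The next construction is close to the one that Ammann, Dahl and Humbert \cite{ADH} use for the Yamabe invariant.

\begin{proposition}\label{prop:handle}
Let $g_0$ be a good metric on $X_0$, and let $X$ be obtained from $X_0$ by attaching a handle of index $p\leq n-2$.
Then $X$ has good metrics arbitrarily close to $g_0$ in $C^{2,1/2}$ on any compact subset of $X_0^\circ$.
\end{proposition}

\begin{proof}
For $p=0$ this is Lemma~\ref{lem:barrier}(3).
Otherwise, let $F$ be the attaching sphere.
Let $c:\RR\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$.
On $[0,4i]\times F$ we take the metric $dt^2+\phi_i^2\gamma_F$, where $\log\phi_i(t)=\int_0^tc(s/i)\,ds$.
We close it up at $t=4i$ by $(D^p,\phi_i(4i)^2\gamma_D)$, where $\gamma_D$ is a fixed metric which is a cylinder over $\gamma_F$ near the boundary.
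Since $\phi_i(4i)\to\infty$, these discs are modelled on the family of Lemma~\ref{lem:Bohm}.
Theorem~\ref{thm:gluing} applies.
\end{proof}

\subsection{Codimension one}
Now $p=m$ and $q=1$.
The models are Euclidean wormholes in the sense of \cite{MM}.
If $G_\mu$ has $\Ric=-(m-1)$, we take $g_\mu=dr^2+\cosh^2r\,g_{G_\mu}$.
We need one further class.

Let $b\geq2$, and consider the Lie algebra with orthonormal basis $Z,e_0,\dots,e_b$ and brackets
\[
[Z,e_j]=D_je_j,\qquad[e_0,e_1]=Pe_2,\qquad[e_0,e_2]=Qe_1,\qquad P\geq Q\geq0 .
\]
Here $D=\diag(D_j)$ must be a derivation, that is, $D_2=D_0+D_1$ if $P\neq0$, and $D_1=D_0+D_2$ if $Q\neq0$.
Put $\lambda=\tr D^2$.
Let $\sg(D,P,Q)$ be the orthogonal direct sum of this algebra and a completely solvable algebra $\eg$ of dimension $m-b-2\geq0$ with $\Ric=-\lambda$.
Its Ricci operator is diagonal, equal to $-\lambda$ on $Z$ and on $\eg$, and
\begin{equation}\label{eq:Ric}
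\Ric(e_j,e_j)=-D_j\tr D+
\begin{cases}
-\frac12(P+Q)^2,&j=0,\\
-\frac12(P^2-Q^2),&j=1,\\
\frac12(P^2-Q^2),&j=2,\\
0,&j\geq3.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:wall}
Let $\cK$ be a compact set of brackets, each of which either has $\Ric=-(m-1)$ or is of the form $\sg(D,P,Q)$ with
\begin{equation}\label{eq:cond}
\scal=-m(m-1),\qquad\lambda<m,\qquad2P^2<m .
\end{equation}
Assume that the brackets of the second kind form a compact set.
Then $\cK$ is a family of models.
\end{lemma}

\begin{proof}
For $\sg(D,P,Q)$, we solve \eqref{eq:ODE} with $A(0)=0$, allowing one scale factor for $\eg$ and one for each of $Z,e_0,\dots,e_b$.
The Ricci operator of such a metric is diagonal, and \eqref{eq:Ric} holds with rescaled $D$, $P$, $Q$.
The last two expressions in \eqref{eq:Gauss} vanish at $r=0$.
By \eqref{eq:div} and the Bianchi identity they satisfy a homogeneous linear ODE, so the metric is Einstein.

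Let $V$ be the volume density of $h_r$.
Let $\theta(r)$ be any of the quantities $\tr D^2$, $-\Ric|_\eg$, $2P^2$, $2Q^2$ that is not identically zero.
We claim that
\[
\big(V(\log\theta)'\big)'\leq2V(\theta-m).
\]
For the first two this is \eqref{eq:ODE}, with equality.
For the third, $(\log P)'=u_2-u_1-u_0$, and so
\[
V^{-1}\big(V(\log P)'\big)'=-m+P^2-Q^2+\tfrac12(P+Q)^2=-m+2P^2-\tfrac12(P-Q)^2 .
\]
The fourth is symmetric.
As $\theta(0)<m$ and $\theta'(0)=0$, every $\theta$ decreases for $r>0$.

Consequently $-m(m-1)\leq\scal_{h_r}\leq0$.
The trace of \eqref{eq:ODE} then gives $m\leq H'+H^2\leq m^2$, so that
\[
\sqrt m\tanh(\sqrt m\,r)\leq H\leq m .
\]
By \eqref{eq:ODE}, the $u_j$ are bounded and the solution is global.
The claim now gives $(\log\theta)'\leq-c<0$ for $r\geq1$.
Hence $\Ric_{h_r}\to0$, $H\to m$ and $u_j\to1$, which proves (M1) and (M2).

Finally, $h_r$ is analytic in $r$, and by \eqref{eq:Gauss} its Taylor series at $0$ is locally determined by $h_0$.
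This gives (M3) and (M4).
\end{proof}

\subsection{A chain of degenerations}
Let $\mu,\nu\in\cK$.
We write $\mu\rightsquigarrow\nu$ if $G_\mu$ carries a sequence of metrics, modelled on $\cK$, which agree with the given one outside compact sets and have $G_\nu$ as a pointed limit.

By interpolation, such metrics can be made isometric to $G_\nu$ on balls whose radii tend to infinity.
Any compactly supported modification of $G_\nu$ can then be inserted in these balls.
A diagonal argument shows that $\rightsquigarrow$ is transitive.

\begin{lemma}\label{lem:moves}
We have $\mu_0\rightsquigarrow\mu_1$ in each of the following cases.
\begin{enumerate}
\item \emph{(Degeneration)} $\mu_s$, $s\in[0,1]$, is a continuous path in $\cK$ which for $s<1$ comes from a smooth path of inner products on a fixed Lie algebra.
\item \emph{(Change of weights)} $\mu_s$, $s\in[-\varepsilon,1]$ with $\varepsilon>0$, is a path in $\cK$ given by the algebras $\RR\ltimes_{D+sD'}\hg$ and a smooth path of inner products, where $D$ and $D'$ are commuting derivations of $\hg$.
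\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $s_1<1$.
At each point of the group, use the inner product with parameter $s_1\chi$.
Here $\chi$ has values in $[0,1]$ and compact support, equals $1$ at some point, and has small derivatives.
As these derivatives tend to zero, the pointed limits are the $G_{\mu_s}$ with $s\leq s_1$.
Now let $s_1\to1$ and take a diagonal sequence.

(2) Choose $\psi\in C^\infty_c(\RR)$ with $-\varepsilon\leq\psi'\leq1$ and $\psi'(0)=1$.
Let $\mathsf H$ be the group of $\hg$, with a left-invariant frame $Y_a$, and let $\chi$ be a function on $\mathsf H$ as in (1).
On $\RR\times\mathsf H$ consider the frame
\[
\partial_\tau,\qquad\exp\big(\tau D+i\chi\psi(\tau/i)D'\big)Y_a\qquad(i=1,2,\dots),
\]
and in this frame the inner product with parameter $s=\chi\psi'(\tau/i)$.
Outside a compact set this is $G_{\mu_0}$.

Suppose for a moment that $\chi$ is a constant in $[0,1]$.
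The exponential factor at $\tau=\tau_1$ is an automorphism of $\hg$.
After we apply its inverse, the frame near $\tau_1$ converges, as $i\to\infty$, to $\partial_\tau$, $e^{(\tau-\tau_1)(D+sD')}Y_a$.
So the limits are the $G_{\mu_s}$, and $s=1$ occurs when $\chi=1$.
For fixed $i$, only a compact range of $\tau$ is affected.
Hence the same conclusion holds for $\chi=\chi_i$, provided that the derivatives of $\chi_i$ tend to zero fast enough.
\end{proof}

Products of hyperbolic spaces will always be scaled so that $\Ric=-(m-1)$.

\begin{lemma}\label{lem:chain}
Let $\mathsf G$ be $(\HH^2)^{m/2}$ if $m$ is even, and $\HH^3\times(\HH^2)^{(m-3)/2}$ if $m$ is odd.
There is a family of models $\cK$ with $q=1$, all of whose groups have negative Ricci curvature, such that $\mathsf G\rightsquigarrow\HH^m$.
\end{lemma}

\begin{proof}
By induction, it suffices to pass from $\HH^2\times\HH^b\times\mathsf E$ to $\HH^{b+2}\times\mathsf E$.
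Here $b\geq2$, and $\mathsf E$ is a product of hyperbolic planes with Lie algebra $\eg$.
The set $\cK$ will consist of $\HH^m$ and the finitely many paths that we use.

For a non-zero traceless diagonal matrix $S$, consider $(\RR\Id\oplus\RR S)\ltimes\RR^b$, with the inner product $\frac1{m-1}\tr(S_1S_2)$ on the first factor.
It has $\Ric=-(m-1)$ (cf.\ \cite{He}), and it is $\HH^2\times\HH^b$ when $S=\diag(b-1,-1,\dots,-1)$.
By Lemma~\ref{lem:moves}(2), we move $S$ linearly to $\diag(1,-1,0,\dots,0)$.
After a rotation of the first two coordinates by $\pi/4$, the direct sum with $\eg$ is $\sg(D,P_0,P_0)$.
Here $2P_0^2=m-1$, and $D$ is proportional to $\diag(0,1,\dots,1)$.

We then follow four paths, in which $D$ is a positive multiple of $\diag(d)$:
\[
\begin{array}{c|c|c|c}
d&P&Q&\text{case of Lemma~\ref{lem:moves}}\\ \hline
(0,1,1,1,\dots,1)&P_0&(1-s)P_0&(1)\\
(s,1,1+s,1,\dots,1)&P_0&0&(2)\\
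(1,1,2,1,\dots,1)&(1-s)P_0&0&(1)\\
(1,1,2-s,1,\dots,1)&0&0&(2)
\end{array}
\]
The multiple, and with it the scale of $\eg$, is determined by $\scal=-m(m-1)$.
With $\tau=(\sum d_j)^2/\sum d_j^2\leq b+1$, this condition reads
\[
\lambda\,(m-1+\tau-b)=m(m-1)-\tfrac12(P+Q)^2 .
\]
The last path ends at $\HH^{b+2}\times\mathsf E$, with $\lambda=m-1$.

We check \eqref{eq:cond} for $s\in[0,1]$.
Along the four paths, $(\sum d_j)^2-b\sum d_j^2$ is respectively
\[
0,\qquad2bs(1-s)+4s^2,\qquad4,\qquad bs(2-s)+(2-s)^2 .
\]
Thus $\tau\geq b$, with strict inequality whenever $P=0$.
It follows that $\lambda<m$, and clearly $2P^2<m$.

Next we check that $\Ric<0$, using \eqref{eq:Ric}.
For $e_0$, either $D_0>0$ or $P>0$.
For $e_2$, note that $D_2$ is a largest weight, so
\[
D_2\tr D\geq\lambda\geq\frac{(m-1)^2}m>\frac{m-1}4\geq\frac{P^2}2 .
\]
The other directions are immediate.
All the required inequalities are strict, so they persist for slightly negative $s$ on the second and fourth paths.
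Lemmas~\ref{lem:wall} and \ref{lem:moves} complete the proof.
\end{proof}

\begin{proposition}\label{prop:Sigma}
There are closed connected Riemannian $m$-manifolds $\Sigma_i$, modelled on the family $\cK$ of Lemma~\ref{lem:chain}, such that $\Sigma_i$ embeds smoothly in $\RR^n$ and contains a ball isometric to a ball of radius $5i$ in $\HH^m$.
\end{proposition}

\begin{proof}
Tile $\HH^2$ by regular right-angled pentagons and $\HH^3$ by regular right-angled dodecahedra.
As in \cite{Sc}, any ball lies in a compact right-angled polytope made of tiles, namely the intersection of all the half-spaces of the tiling that contain the ball.
Take a product of such polytopes in $\mathsf G$, and double it successively along each of its facets.
This gives a closed connected manifold $\Sigma$ which is locally isometric to $\mathsf G$ and contains an arbitrarily large ball of $\mathsf G$.
It covers a fixed compact orbifold, so its injectivity radius has a uniform lower bound.

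If $W$ is the initial polytope, then $W\times\RR$ embeds in $\RR^n$.
This property is inherited by the double of a manifold with corners $W$ along a face.
Indeed, if $\ell$ is a defining function of the face, the double is diffeomorphic to the two-sided hypersurface $\{y^2=\ell\}$ of $W\times\RR$.
Hence $\Sigma$ embeds in $\RR^n$.
It remains to insert the modifications given by Lemma~\ref{lem:chain} in the large ball.
\end{proof}

Suppose that a handle $D^m\times D^1$ of index $n-1$ is attached to $X_0$ along $S^{m-1}\times D^1$.
By a \emph{wall} for this handle we mean a closed tubular neighborhood of a compact connected hypersurface of $D^m\times(-1,1)$ which agrees with $D^m\times\{0\}$ near $S^{m-1}\times D^1$ and has no other boundary.

\begin{proposition}\label{prop:wall}
Let $g_0$ be a good metric on $X_0$, and let a handle of index $n-1$ be given.
There are walls $W_i$ for it, and good metrics on $X_0\cup W_i$, which converge to $g_0$ in $C^{2,1/2}$ on compact subsets of $X_0^\circ$.
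\end{proposition}

\begin{proof}
Let $F=S^{m-1}$ be the attaching sphere.
Let $\gamma_s$ be a path of metrics on $F$, equal to $\gamma_F$ for $s\leq2$ and to $\frac14g_{S^{m-1}}$ for $s\geq3$.
On $[0,3i]\times F$ we take $dt^2+e^{2t}\gamma_{t/i}$, and on $[3i,4i]\times F$ we interpolate to $dt^2+\sinh^2t\,g_{S^{m-1}}$.
At $t=4i$ we attach the complement in $\Sigma_i$ of the concentric ball of radius $4i$.
The resulting manifolds $M_i$ satisfy the hypotheses of Theorem~\ref{thm:gluing}.

Now $M_i$ is a connected sum $D^m\#\Sigma_i$.
We realize it inside the handle as the ambient connected sum of $D^m\times\{0\}$ with a small copy of $\Sigma_i\subset\RR^n$, reflected if necessary.
\end{proof}

\section{General open manifolds}\label{sec:general}

Let $N$ be an open $n$-manifold.
A compact submanifold $X\subset N$ of codimension zero is \emph{full} if no component of $N\smallsetminus X$ is relatively compact.
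Every compact set lies in a full submanifold.

We use the following standard fact.
If $X\subset Y^\circ$ are compact $n$-manifolds and every component of $Y\smallsetminus X$ meets $\partial Y$, then $Y$ is obtained from $X$ by attaching handles of index at most $n-1$, in order of increasing index.

To fill in a wall to the whole handle one needs further handles of index $n-1$.
Since $n\geq4$, these can be pushed towards infinity.

\begin{proposition}\label{prop:step}
Let $X\subset N$ be full, possibly empty, with a good metric $g$.
Let $K\subset X^\circ$ and $K'\subset N$ be compact, and let $\varepsilon>0$.
Then there is a full $X'\subset N$, containing $X\cup K'$ in its interior, with a good metric that is $\varepsilon$-close to $g$ in $C^{2,1/2}(K)$.
\end{proposition}

\begin{proof}
Choose a full $Y$ with $X\cup K'\subset Y^\circ$.
As $X$ is full, every component of $Y\smallsetminus X$ meets $\partial Y$.
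Let $X_1$ be the union of $X$, a collar, and the handles of index at most $n-2$.
Then $Y$ consists of $X_1$, disjoint handles $Z_1,\dots,Z_l$ of index $n-1$, and a collar of $\partial Y$.
By Propositions~\ref{prop:handle} and \ref{prop:wall}, there are walls $W_j\subset Z_j$ such that
\[
X_2=X_1\cup W_1\cup\dots\cup W_l
\]
has a good metric as close to $g$ on $K$ as we wish.

The wall $W_j$ separates the ball $Z_j=D^m\times D^1$ into two components, each containing one of the faces $D^m\times\{\pm1\}$.
Thus every component of $Y\smallsetminus X_2$ meets $\partial Y$.
Take a handle decomposition of $Y$ on $X_2$ as above, and let $X_3$ be the union of $X_2$ and its handles of index at most $n-2$.
By Proposition~\ref{prop:handle}, $X_3$ has a good metric which is $\varepsilon$-close to $g$ on $K$.
After adding a collar, $X_3$ is the complement in $Y$ of thin tubular neighborhoods of finitely many disjoint arcs.
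These arcs are the cocores of the remaining handles; they lie in $Y\smallsetminus X_2$ and have their ends on $\partial Y$.

Whenever one of the arcs enters some $Z_j$, it leaves through the same face, because it misses $W_j$.
Since $Z_j$ is a ball and the face is a disc, the arc is homotopic in $Y\smallsetminus X_1$, with fixed ends, into a collar of $\partial Y$ that is disjoint from $K'$.
As $n\geq4$, a generic homotopy of disjoint arcs is an isotopy.
It extends to an isotopy of $Y$ fixing $X_1$ and $\partial Y$.
Let $X'$ be the image of $X_3$.
It contains $X\cup K'$ in its interior, and it is full because the removed tubes meet $\partial Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start from the empty set and apply Proposition~\ref{prop:step} repeatedly.
This gives full submanifolds $X^1\subset X^2\subset\cdots$ exhausting $N$, with good metrics $g^j$.
Once $g^j$ is chosen, we choose a compact set $K_j\subset(X^j)^\circ$ that contains $X^{j-1}$ and the closed $g^j$-neighborhood of radius one of $K_{j-1}$.
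This is possible because $g^j$ is complete.
We then take $g^{j+1}$ very close to $g^j$ on $K_j$.

If the errors decrease fast enough, then $g^j$ converges in $C^{2,1/2}_{\mathrm{loc}}$ to a metric $g$ on $N$ with $\Ric_g=-mg$, and $g\geq\frac14g^j$ on $K_j$.
A divergent path crosses $K_j\smallsetminus K_{j-1}$ for all large $j$, each time with length at least $\frac12$.
Hence $g$ is complete.

By \cite{DK}, an Einstein metric of class $C^{2,1/2}$ is real analytic in harmonic coordinates.
The harmonic atlas is $C^3$-compatible with that of $N$, so it defines a smooth manifold diffeomorphic to $N$.
This completes the proof.
\end{proof}

\begin{remark}
The construction may take infinitely many steps even when $N$ is the interior of a compact manifold, and we do not claim that $g$ is conformally compact or has bounded curvature.
The bound $n\geq4$ is sharp, as $S^2\times\RR$ shows.
\end{remark}

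\end{document}
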